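\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capp}{\operatorname{Cap}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\wt}[1]{{\widetilde{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Harmonic measure and general gauge functions]{The mutual singularity of harmonic measure and Hausdorff measure for general gauge functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^{n+1}$, $n\geq2$, be an arbitrary open set, and let $h$ be a gauge function such that $h(r)/r^n$ is almost increasing and tends to $0$ as $r\to0$, no matter how slowly. We prove that harmonic measure and $\HH^h$ are mutually singular on every set of finite $\HH^h$ measure. This extends a theorem of Tolsa, which deals with $h(r)=r^s$, $s>n$, under a capacity density condition. We also prove a converse. In a class of gauges that contains all the regularly varying ones, the harmonic measure of some domain is mutually absolutely continuous with $\HH^h$ on a set of positive and finite measure if and only if $h$ is not of the above type and $\liminf_{r\to0}h(r)/r^{n-1}=0$.
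\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the following question: for which functions $h$ can harmonic measure in $\R^{n+1}$ have the same null sets as the Hausdorff measure $\HH^h$ on some piece of the boundary? Given an open set $\Omega\subset\R^{n+1}$ and a pole $p\in\Omega$, by harmonic measure we mean the measure $\omega=\omega^p$ on $\partial\Omega$ which represents the value at $p$ of the solution of the Dirichlet problem for the Laplacian.

In the plane, Makarov \cite{Mak} showed that gauges finer than powers are needed to describe the harmonic measure of simply connected domains. For general planar domains, Jones and Wolff \cite{JW} proved that $\omega$ has dimension at most $1$, and Wolff \cite{W1} that it is carried by a set of $\sigma$-finite length. In particular, $\omega$ is singular with respect to $\HH^h$ whenever $h(r)=o(r)$.

Nothing like this holds when $n\geq2$. Write $\dim\omega$ for the least Hausdorff dimension of a Borel set carrying $\omega$, and let
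$$d_*=\sup\{\dim\omega:\ \Omega\subset\R^{n+1}\text{ is a domain}\}.$$
Bourgain \cite{Bo} proved that $d_*<n+1$, while the snowflakes of Wolff \cite{W2} (see \cite{LVV} for $n\geq3$) show that
\begin{equation}\label{eqwolff}
d_*>n.
\end{equation}
The value of $d_*$ is unknown; see \cite{BJ} and the references there for recent upper bounds. Mutual absolute continuity with a Hausdorff measure is nevertheless very restrictive. If it holds for $\HH^n$ on a set $E$ with $\HH^n(E)<\infty$, then $E$ is $n$-rectifiable \cite{AHM3TV}. For $\HH^s$ with $s>n$, Azzam and Mourgoglou \cite{AM} ruled it out in uniform domains satisfying a non-degeneracy condition. Tolsa \cite{To} dispensed with the uniformity. He showed that $\omega$ and $\HH^s$, $s>n$, are never mutually absolutely continuous on a set $E$ with $0<\HH^s(E)<\infty$ which satisfies the local capacity density condition (CDC), that is, $\capp(B(x,r)\setminus\Omega)\geq c\,r^{n-1}$ for $x\in E$ and small $r$. He left open whether the CDC is needed. Two related results are Azzam's dimension drop for $s$-AD-regular boundaries with $s>n$ \cite{Az}, and the theorem of Lloret and Tolsa \cite{LT} that $\omega(B(x,r))/r^n$ fails to be almost monotone in $r$ at almost every point where it tends to $0$. In the opposite direction, there are planar Cantor sets of every dimension $s\in(0,1)$ with no dimension drop, and for small $s$ already the examples of David, Jeznach and Julia have harmonic measure comparable to $\HH^s$; see \cite{DJJ}, \cite{CJT}.

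Some terminology is needed for our statements. A \emph{gauge} is a continuous non-decreasing function $h:(0,\infty)\to(0,\infty)$ with $h(0^+)=0$ and $h(2r)\leq C\,h(r)$. The doubling condition is harmless, see Section \ref{secmeas}. A positive function $f$ is \emph{almost increasing} if $f(r)\leq Cf(R)$ for $0<r\leq R\leq1$, and \emph{almost decreasing} if $1/f$ is almost increasing. The relevant condition turns out to be
\begin{equation}\label{eqmono}
\frac{h(r)}{r^n}\ \text{ is almost increasing}\qquad\text{and}\qquad\lim_{r\to0}\frac{h(r)}{r^n}=0.
\end{equation}

Our first result is the following.

\begin{theorem}\label{teo1}
Let $n\geq2$, let $\Omega\subset\R^{n+1}$ be any open set, and let $h$ be a gauge satisfying \eqref{eqmono}. Then
\begin{equation}\label{eqzeroinf}
\limsup_{r\to0}\frac{\omega(B(x,r))}{h(r)}\in\{0,\infty\}\quad\text{ for $\omega$-a.e.\ $x$.}
\end{equation}
Consequently, $\omega|_E$ and $\HH^h|_E$ are mutually singular for every Borel set $E\subset\partial\Omega$ of $\sigma$-finite $\HH^h$ measure. If they are also mutually absolutely continuous, then $\HH^h(E)=\omega(E)=0$.
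\end{theorem}

The case $h(r)=r^s$ is Tolsa's theorem without the CDC. This is by far the easiest case. The main point is that the theorem reaches all the way to codimension $1$: it applies, for instance, to $h(r)=r^n/\log\log(1/r)$. Together with \cite{AHM3TV}, it shows that if $h(r)/r^n$ is almost increasing, and $\omega$ and $\HH^h$ are mutually absolutely continuous on $E$ with $0<\HH^h(E)<\infty$, then $h(r)\approx r^n$ near $0$ and $E$ is $n$-rectifiable.

One might take the monotonicity in \eqref{eqmono} for a technical assumption. Our second result shows that \eqref{eqmono} is exactly the obstruction, apart from the trivial one coming from polar sets.

\begin{theorem}\label{teo2}
Let $n\geq2$ and let $h$ be a gauge such that
\begin{equation}\label{eqindex}
\frac{h(r)}{r^{s_0}}\ \text{ is almost decreasing for some $s_0<d_*$.}
\end{equation}
The following are equivalent:
\begin{itemize}
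\item[(a)] There are an open set $\Omega\subset\R^{n+1}$ and a Borel set $E\subset\partial\Omega$ with $0<\HH^h(E)<\infty$ such that $\omega|_E$ and $\HH^h|_E$ are mutually absolutely continuous.
\item[(b)] There are $\Omega$ and $E$ as in {\rm(a)} such that, in addition, $\Omega$ is connected, $\partial\Omega$ is compact, and $\omega(\partial\Omega\setminus E)=0$.
\item[(c)] The condition \eqref{eqmono} fails, and $\liminf_{r\to0}h(r)/r^{n-1}=0$.
\end{itemize}
The equivalence also holds for every gauge which is regularly varying at $0$, of any index.
\end{theorem}

For example, $r^n(\log\frac1r)^{-\gamma}$ satisfies (a) for no $\gamma>0$, whereas
$$h(r)=r^n\Big(\log\frac1r\Big)^{-2+\sin\log\log\frac1r}$$
satisfies (b). Tolsa's theorem is unstable in the same way: if $n<s<d_*$ and $L(r)\to\infty$ as $r\to0$, however slowly, then some gauge with $r^s\leq h(r)\leq L(r)\,r^s$ near $0$ satisfies (b). The number $d_*$ in \eqref{eqindex} cannot be replaced by any larger one. Both facts are checked in Section \ref{secsharp}. We do not classify the strongly oscillating gauges which satisfy neither \eqref{eqmono} nor \eqref{eqindex}, and we do not claim that the domains in (b) satisfy the CDC. The second condition in (c) also appears in the work of Hansen and Netuka \cite{HN} on harmonic measures carried by sets of zero $\HH^h$ measure.

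Theorem \ref{teo1} rests on an inequality for the level sets of the Green function (Lemma \ref{lemkey}). It comes from an integration by parts in the spirit of \cite{LV} and \cite{To}, and its advantage is that it survives blowups. Blowups and touching balls were applied to this problem in \cite{AM}, touching points are used in \cite{LT} too, and blowups of Green functions in arbitrary domains appear in \cite{TV}. Two further devices that we use can be found, in slightly different form, in \cite[Section 2]{BJ}: deducing the decay of the Green function from the growth of $\omega$ without any CDC, and spreading $\omega$ over balls of Whitney size. For Theorem \ref{teo2}, the only information we take from Wolff's construction is \eqref{eqwolff}. We modify the boundary by adding small balls, as is customary since \cite{JW}. The balls are selected by a penalized extremal problem for the capacity, which was suggested by the functional of Alt and Caffarelli \cite{AC}.

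\section{Preliminaries}

The notation $a\lesssim b$ stands for $a\leq Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. Unless otherwise indicated, the constants depend only on $n$ and on the gauge $h$. Balls are closed unless we say otherwise, and $\NN_\delta(A)$ is the closed $\delta$-neighborhood of $A$. We always assume $n\geq2$, and we set
$$\vphi(r)=\frac{h(r)}{r^n},\qquad\psi(r)=\frac{h(r)}{r^{n-1}}=r\,\vphi(r).$$

\subsection{Measures}\label{secmeas}

For a Radon measure $\mu$, let $\Theta^{h,*}(x,\mu)=\limsup_{r\to0}\mu(B(x,r))/h(r)$. For a Borel set $A$ and $0<\lambda<\infty$,
\begin{equation}\label{eqdens}
\begin{aligned}
\Theta^{h,*}(\cdot,\mu)\leq\lambda\ \text{ on $A$}&\quad\Longrightarrow\quad\mu(A)\lesssim\lambda\,\HH^h(A),\\
\Theta^{h,*}(\cdot,\mu)\geq\lambda\ \text{ on $A$}&\quad\Longrightarrow\quad\mu(A)\gtrsim\lambda\,\HH^h(A).
\end{aligned}
\end{equation}
See \cite{RT}, or the proof of \cite[Theorem 6.9]{Mat}.

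If $h$ is not doubling, consider $\wt h(r)=\inf_{0<t\leq r}(r/t)^{n+1}h(t)$. Subdividing the sets of a covering, one sees that $\HH^{\wt h}\approx\HH^h$ in $\R^{n+1}$. Either $\wt h\equiv0$, or $\wt h$ is a doubling gauge which inherits \eqref{eqmono} from $h$. So the singularity statement in Theorem \ref{teo1} holds for non-doubling $h$ as well.

\subsection{Subharmonic functions}

Let $\EE(x)=|x|^{1-n}$, so that $-\Delta\EE=c_n\delta_0$, and write $U\mu=\EE*\mu$. The Riesz measure of a subharmonic function $u$ is $\mu_u=c_n^{-1}\Delta u$. If $u\geq0$, then $u$ is locally bounded and so $\mu_u$ vanishes on polar sets. As usual, q.e.\ means outside a polar set. Our references for potential theory are \cite{AG} and \cite{La}.

Jensen's formula reads
\begin{equation}\label{eqjensen}
\frac1{\HH^n(\partial B(x,r))}\int_{\partial B(x,r)}u\,d\HH^n-u(x)=(n-1)\int_0^r\frac{\mu_u(B(x,t))}{t^n}\,dt.
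\end{equation}
Hence, if $u\geq0$ is subharmonic in a neighborhood of $B(x,2r)$, then
\begin{equation}\label{eqj1}
\mu_u(B(x,r))\lesssim r^{n-1}\sup_{B(x,2r)}u,
\end{equation}
and, majorizing $u$ by its Poisson integral,
\begin{equation}\label{eqj2}
\sup_{B(x,r)}u\lesssim\int_0^{2r}\frac{\mu_u(B(x,t))}{t^n}\,dt\qquad\text{if $u(x)=0$.}
\end{equation}
This last estimate is our substitute for the CDC.

The next lemma is a known form of Kato's inequality, also called Grishin's lemma. The proof is short and we include it.

\begin{lemma}\label{lemkato}
If $0\leq u\leq v$ are subharmonic in an open set, then $\mu_u\leq\mu_v$ on $\{v=0\}$.
\end{lemma}

\begin{proof}
If $v(x)=0$, then $\int_0^r(\mu_v-\mu_u)(B(x,t))\,t^{-n}\,dt\geq0$ for all small $r$, by \eqref{eqjensen}. So $\mu_u(B(x,t))\leq\mu_v(B(x,t))$ for some arbitrarily small $t$. Let $A\subset\{v=0\}$ be compact and let $W\supset A$ be open. By Vitali's theorem for Radon measures, $\mu_u$-almost all of $A$ is covered by disjoint balls of this kind contained in $W$. Thus $\mu_u(A)\leq\mu_v(W)$, and the lemma follows by regularity.
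\end{proof}

\subsection{Newtonian capacity and harmonic measure}

The harmonic measure $\omega=\omega^p$ is the balayage of $\delta_p$ onto $\Omega^c$. The Green function $g=\EE(\cdot-p)-U\omega$ is non-negative and subharmonic in $\R^{n+1}\setminus\{p\}$, with Riesz measure $\omega$. It vanishes q.e.\ on $\Omega^c$, and therefore $\omega$-a.e.

For a compact set $K$, we denote by $e_K$ its equilibrium measure, normalized to have mass $\capp(K)$, and we put
$$u_K=1-Ue_K.$$
The function $u_K$ is subharmonic with Riesz measure $e_K$, and $0\leq u_K\leq1$. It vanishes q.e.\ on $K$ and everywhere in the interior of $K$. For a ball, $\capp(B(x,r))=r^{n-1}$ and $u_{B(x,r)}\lesssim\dist(\cdot,B(x,r))/r$. If $\Omega$ is the unbounded component of $K^c$, then $e_K$ is a multiple of the average of $\omega^p$ over the points $p$ of a large sphere. By Harnack's inequality, $e_K$ and $\omega^p$ are mutually absolutely continuous.

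\begin{lemma}\label{lemcomp}
Let $S\subset B(x,r)$ be compact. Let $u\geq0$ be subharmonic in a neighborhood of $B(x,2r)$, with $u=0$ q.e.\ on $S$.
\begin{itemize}
\item[(a)] If $u\leq\lambda$ in $B(x,2r)$, then $u\lesssim\lambda\,u_S$ in $B(x,2r)$, and $\mu_u|_S\lesssim\lambda\,e_S$.
\item[(b)] If $u$ is harmonic off $S$ and $u\geq\lambda$ on $\partial B(x,2r)$, then $\mu_u|_S\geq\lambda\,e_S$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\partial B(x,2r)$ we have $1-2^{1-n}\leq u_S\leq1$. The maximum principle, which allows a polar exceptional set, gives $u\lesssim\lambda u_S$ in case (a) and $\lambda u_S\leq u$ in case (b). Now apply Lemma \ref{lemkato}.
\end{proof}

For the same reason, if $K\subset K'$ are compact, then
\begin{equation}\label{eqmon}
u_{K'}\leq u_K\qquad\text{and}\qquad e_{K'}|_K\leq e_K.
\end{equation}
Let $I(\nu)=\int U\nu\,d\nu$ be the energy, which is a positive definite quadratic form. Since $\int Ue_K\,de_{K'}=\int Ue_{K'}\,de_K=\capp(K)$, we have
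\begin{equation}\label{eqenergy}
\capp(K')-\capp(K)=I(e_{K'}-e_K)=\int_{K'\setminus K}u_K\,de_{K'}.
\end{equation}
As $\capp(\NN_\delta(K))\to\capp(K)$ when $\delta\to0$, the first identity and the Cauchy--Schwarz inequality for the energy yield the following.

\begin{lemma}\label{lemstab}
Let $K$ be compact, and let $K'$ range over the compact sets with $K\subset K'\subset\NN_\delta(K)$. As $\delta\to0$, we have $u_{K'}\to u_K$ in $L^1_{loc}$ and $e_{K'}\to e_K$ weakly. In particular, given a closed set $A$ and $\ve>0$, if $\delta$ is small enough then $e_{K'}(A)\leq e_K(A)+\ve$ for all such $K'$.
\end{lemma}

\section{The key inequality and the main idea}

\subsection{The key inequality}

Let $E$ be a compact set with $0\in E$, and write $\delta_E=\dist(\cdot,E)$. We consider functions $u$ which are subharmonic in a neighborhood of $B(0,8)$ and satisfy
\begin{equation}\label{eqhyp}
0\leq u\leq\delta_E\,\beta(\delta_E)\quad\text{ in $B(0,8)$,}
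\end{equation}
for some non-decreasing $\beta:[0,\infty)\to[0,1]$ with $\beta(0^+)=0$. It is essential that no constant below depends on $\beta$.

\begin{lemma}[Key inequality]\label{lemkey}
Let $u$ and $E$ be as above, and let $\ve>\mu_u(B(0,8)\setminus E)$. There is a function $\wt u$, smooth in a neighborhood of $B(0,5)$, with the following properties:
\begin{itemize}
\item[(a)] $|\nabla\wt u|\lesssim1$ in $B(0,5)$, and $\|\wt u-u\|_{L^1(B(0,5))}\lesssim\ve$.
\item[(b)] $|\Delta\wt u(y)|\lesssim\ve\,\delta_E(y)^{-n-1}$ if $y\in B(0,5)$ and $\delta_E(y)\geq\ve$.
\item[(c)] For all $t>0$ and all smooth $\zeta$ supported in $B(0,5)$ with $0\leq\zeta\leq1$,
\begin{equation}\label{eqkey}
\int\zeta^2\,|\nabla\wt u|^2\,d\mu_{(u-t)^+}\lesssim t\int\big(|\nabla\zeta|^2+|\Delta\zeta|\big)\,dy+\ve.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mu=\mu_u|_{B(0,7)}$. Since $u\leq8$ in $B(0,8)$, \eqref{eqjensen} gives $\|\mu\|\lesssim1$. Choose $0<\kappa<\min(1,\ve)$ with $\beta(2\kappa)\leq\ve$, and set
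$$\ell(y)=\frac{\delta_E(y)+\kappa}{100}.$$
Let $\eta$ be a smooth radial probability density supported in $B(0,1)$, and let $\eta_\ell=\ell^{-n-1}\eta(\cdot/\ell)$. The kernel $k_\ell=\EE-\EE*\eta_\ell$ is non-negative, is supported in $B(0,\ell)$, and has integral $c\,\ell^2$. Define
$$\wt u(y)=u(y)+\int k_{\ell(\xi)}(y-\xi)\,d\mu(\xi).$$
Then $\|\wt u-u\|_{1}\lesssim\int\ell^2\,d\mu\lesssim\mu(E^c)+\kappa^2\lesssim\ve$. In the interior of $B(0,7)$,
\begin{equation}\label{eqlap}
\Delta\wt u(y)=c_n\int\eta_{\ell(\xi)}(y-\xi)\,d\mu(\xi).
\end{equation}
The right hand side is smooth because $\ell\geq\kappa/100$, so we may take $\wt u$ to be smooth there.

Fix $y\in B(0,5)$ and write $\ell=\ell(y)$, $b=\beta(108\,\ell)$. By \eqref{eqhyp}, $u\lesssim\ell b$ in $B(y,8\ell)$, and then $\mu(B(y,4\ell))\lesssim\ell^nb$ by \eqref{eqj1}. The function $\ell(\cdot)$ is $\frac1{100}$-Lipschitz. So, if $B(\xi,\ell(\xi))$ meets $B(y,2\ell)$, then $0.9\,\ell\leq\ell(\xi)\leq1.1\,\ell$ and $\xi\in B(y,4\ell)$. It follows that $|\Delta\wt u|\lesssim b/\ell$ in $B(y,2\ell)$, and that the mean of $|\wt u|$ over this ball is $\lesssim\ell b$. By the interior gradient estimate, the field $V=\nabla\wt u$ satisfies
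\begin{equation}\label{eqV}
|V(y)|\lesssim\beta(108\,\ell(y))\leq1.
\end{equation}
This proves (a). If $\delta_E(y)\geq\ve$, then $B(y,4\ell)$ does not meet $E$, and (b) follows from \eqref{eqlap}.

Differentiating \eqref{eqlap} gives $|\Delta V(y)|\lesssim\int_{|y-\xi|\leq\ell(\xi)}\ell(\xi)^{-n-2}\,d\mu(\xi)$. From \eqref{eqV}, the bound $u(y)\lesssim\ell b$, and Fubini's theorem, we obtain
\begin{equation}\label{eqerr}
\int\zeta^2|V|^2\,d\mu+\int\zeta^2\,u\,|V|\,|\Delta V|\,dy\lesssim\int\beta(200\,\ell(\xi))^2\,d\mu(\xi)\lesssim\mu(E^c)+\beta(2\kappa)^2\lesssim\ve.
\end{equation}
Let $f=\zeta^2|V|^2$. Since $8\zeta|V||\nabla V||\nabla\zeta|\leq2\zeta^2|\nabla V|^2+8|V|^2|\nabla\zeta|^2$, we have
\begin{align*}
\Delta f&\geq2\zeta^2|\nabla V|^2+2\zeta^2\,V\cdot\Delta V-8\zeta|V||\nabla V||\nabla\zeta|+|V|^2\Delta(\zeta^2)\\
&\geq-2\zeta^2|V|\,|\Delta V|-C\big(|\nabla\zeta|^2+|\Delta\zeta|\big).
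\end{align*}
Finally, $(u-t)^+=u-\min(u,t)$, and so
\begin{align*}
c_n\int f\,d\mu_{(u-t)^+}&=c_n\int f\,d\mu-\int\min(u,t)\,\Delta f\,dy\\
&\leq c_n\int f\,d\mu+2\int\zeta^2\,u\,|V|\,|\Delta V|\,dy+Ct\int\big(|\nabla\zeta|^2+|\Delta\zeta|\big)\,dy.
\end{align*}
Together with \eqref{eqerr}, this gives (c).
\end{proof}

\subsection{The strategy of the proofs}

We describe the arguments informally first. Suppose that the upper $h$-density of $\omega$ is positive and finite on $E$. By \eqref{eqj2} we may assume that $g\lesssim\delta_E\,\vphi(\delta_E)$. Blowing up at a density point of $E$, we get a non-zero Lipschitz function $v\geq0$ which vanishes on a limit set and is harmonic outside it. If $h(r)=r^s$ with $s>n$, then $v$ vanishes faster than linearly on that set, and this contradicts Hopf's lemma. If $\vphi$ varies slowly, the decay of $\vphi$ is lost in the limit, and $v$ could well be the Green function of a half-space. The inequality \eqref{eqkey} is not lost, since it does not involve $\beta$. For the half-space its left hand side stays bounded below as $t\to0$, and this is the contradiction we seek.

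In rough terms, then, the ratio $\omega(B(x,r))/r^n$ can be driven to $0$ on almost all the mass only if it is first allowed to grow by a large factor somewhere. When $\vphi$ is not almost increasing there is room for this growth: there are radii $\sigma<\rho$ with $\vphi(\sigma)\gg\vphi(\rho)$. To prove Theorem \ref{teo2} we move most of the harmonic measure onto about $1/h(\rho)$ balls of radius $\rho$. Then we cover these balls with copies, of size $\sigma$, of a set whose harmonic measure mostly has dimension larger than $s_0$. We repeat both operations infinitely many times.

\section{Proof of Theorem \ref{teo1}}

\begin{lemma}\label{lemmain}
For every $\tau>0$ there is $\ve=\ve(n,\tau)>0$ such that the following holds. If $u$ and $E$ are as in \eqref{eqhyp} and $\mu_u(B(0,1))\geq\tau$, then $\mu_u(B(0,8)\setminus E)\geq\ve$.
\end{lemma}

\begin{proof}
Otherwise there are $u_k$, $E_k$ as in \eqref{eqhyp} with $\mu_{u_k}(B(0,1))\geq\tau$ and $\mu_{u_k}(B(0,8)\setminus E_k)<1/k$. Let $\wt u_k$ be given by Lemma \ref{lemkey} with $\ve=1/k$, and let $W$ be the interior of $B(0,5)$. By (a) in that lemma, after passing to a subsequence, $\wt u_k$ converges uniformly in $W$ to a Lipschitz function $v$, and $u_k\to v$ in $L^1(W)$. We may also assume that $\delta_{E_k}$ converges uniformly in $W$ to some $\delta_\infty$. Then $v$ is subharmonic, $0\leq v\leq\delta_\infty$, $v(0)=0$, and $\mu_v(B(0,1))\geq\tau$.

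By (b) in Lemma \ref{lemkey}, $\Delta\wt u_k\to0$ locally uniformly in $\{v>0\}$. Hence $v$ is harmonic in this open set, and $\nabla\wt u_k\to\nabla v$ locally uniformly there. Since $\mu_{(u_k-t)^+}\to\mu_{(v-t)^+}$ weakly in $W$, \eqref{eqkey} implies that
\begin{equation}\label{eqkeylim}
\int_{\{v>0\}}\zeta^2\,|\nabla v|^2\,d\mu_{(v-t)^+}\lesssim t\int\big(|\nabla\zeta|^2+|\Delta\zeta|\big)\,dy
\end{equation}
for all $t>0$ and all $\zeta\in C_c^\infty(W)$ with $0\leq\zeta\leq1$.

As $\mu_v(B(0,1))>0$, there is $y_0\in B(0,2)$ with $v(y_0)>0$. Let $B$ be the largest open ball centered at $y_0$ in which $v>0$. Its radius $R$ is at most $2$, and $v(z)=0$ for some $z\in\partial B$. Let $\nu$ be the inner unit normal of $B$ at $z$, and let $H=\{y:y\cdot\nu>0\}$. For $y$ in a compact subset of $H$ and $r$ small, the Poisson formula gives
$$v_r(y):=\frac{v(z+ry)}r=c\,\Big(2\,y\cdot\nu-\frac{r|y|^2}R\Big)\int_{\partial B}\frac{v(\xi)}{|z+ry-\xi|^{n+1}}\,d\HH^n(\xi).$$
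The left hand side stays bounded as $r\to0$, because $v$ is Lipschitz. By Fatou's lemma, the integral $\int_{\partial B}v(\xi)|z-\xi|^{-n-1}\,d\HH^n(\xi)$ is finite. It is positive because $v(y_0)>0$. Moreover, $|z+ry-\xi|\geq c'|z-\xi|$ for $\xi\in\partial B$, with $c'>0$ depending on the compact set. By dominated convergence, there is $\alpha>0$ such that $v_r(y)\to\alpha\,y\cdot\nu$ in $H$. By harmonicity the convergence is locally uniform, together with the gradients.

The inequality \eqref{eqkeylim} is invariant under the rescaling $v\mapsto v_r$. We apply it to $v_r$ with a fixed $\zeta$ which equals $1$ in $B(0,1)$, discard the part of the integral outside $H$, and let $r\to0$. The Riesz measure of $(\alpha\,y\cdot\nu-t)^+$ is $c_n^{-1}\alpha$ times the surface measure of the hyperplane $\{y\cdot\nu=t/\alpha\}\subset H$. So we obtain $\alpha^3\lesssim t$ for all $t\in(0,\alpha/2)$, which is absurd.
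\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
Suppose that \eqref{eqzeroinf} fails. Then there are a compact set $E\subset\partial\Omega$ with $\omega(E)>0$ and constants $A$ and $0<r_0<\min(1,\dist(p,\partial\Omega))$ such that, for all $x\in E$,
$$g(x)=0,\qquad\Theta^{h,*}(x,\omega)>0,\qquad\omega(B(x,r))\leq A\,h(r)\ \text{ for $r\leq r_0$.}$$
Since $\vphi$ is almost increasing and $h$ is doubling, \eqref{eqj2} gives
\begin{equation}\label{eqgreen}
g(y)\lesssim A\int_0^{2\delta_E(y)}\vphi(t)\,dt\lesssim A\,\delta_E(y)\,\vphi(\delta_E(y))\qquad\text{if $0<\delta_E(y)\leq r_0/2$.}
\end{equation}
Let $x\in E$ be a density point of $E$ with respect to $\omega$. Take $c_1>0$ and $r_k\to0$ with $\omega(B(x,r_k))\geq c_1h(r_k)$, and set
$$u_k(y)=\frac{g(x+r_ky)}{C_1\,r_k\,\vphi(r_k)},\qquad E_k=\frac{E-x}{r_k}.$$
We have $\vphi(t)\lesssim\vphi(r_k)$ for $t\leq8r_k$, and $\vphi(0^+)=0$. So, for a suitable $C_1\approx A$ and all large $k$, \eqref{eqgreen} shows that $u_k$ and $E_k$ satisfy \eqref{eqhyp} with some function $\beta_k$. Further,
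$$\mu_{u_k}(B(0,1))=\frac{\omega(B(x,r_k))}{C_1h(r_k)}\geq\frac{c_1}{C_1},$$
while
$$\mu_{u_k}(B(0,8)\setminus E_k)=\frac{\omega(B(x,8r_k)\setminus E)}{C_1h(r_k)}\lesssim\frac{\omega(B(x,8r_k)\setminus E)}{\omega(B(x,8r_k))}\longrightarrow0.$$
This contradicts Lemma \ref{lemmain}, and \eqref{eqzeroinf} is proved.

By \eqref{eqdens}, the set $\{\Theta^{h,*}(\cdot,\omega)=\infty\}$ is $\HH^h$-null, and $\{\Theta^{h,*}(\cdot,\omega)=0\}$ meets each set of $\sigma$-finite $\HH^h$ measure in an $\omega$-null set. The remaining assertions follow.
\end{proof}

\section{The blocks $K^\ve$, the coatings, and the balls $B_j$}\label{secblocks}

In this section $h$ satisfies \eqref{eqindex} and $\liminf_{r\to0}\psi(r)=0$, and we assume that we are in one of two cases:
\begin{itemize}
\item[(A)] $\vphi(r)\to\infty$ as $r\to0$;
\item[(B)] $\liminf_{r\to0}\vphi(r)=0$, and $\vphi$ is not almost increasing.
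\end{itemize}
By \eqref{eqwolff}, we may increase $s_0$ so that $n<s_0<d_*$. Fix $s\in(s_0,d_*)$, and write $a_0=s_0-n$ and $a=s-n$. Thus $0<a_0<a$ and
\begin{equation}\label{eqa0}
\vphi(r)\gtrsim(r/R)^{a_0}\,\vphi(R)\quad\text{ for $0<r\leq R\leq1$.}
\end{equation}
A pair $(K,F)$ of compact sets with $\varnothing\neq F\subset K$ will be called \emph{admissible} if there is a constant $C_K$ such that
$$u_K\leq C_K\dist(\cdot,F)^{1+a}\quad\text{ in $\R^{n+1}$.}$$

\subsection{The blocks $K^\ve$}

We need admissible pairs in which $F$ carries nearly all of $e_K$. A related reduction, from general domains to equilibrium measures of self-similar sets, is attributed to Colbrook and Sadeghi in \cite[Section 1.3]{BJ}. We give a direct argument. For a compact set $K$, let
$$\sing(K)=\max\{e_K(Y):\ Y\text{ Borel},\ \HH^s(Y)=0\}.$$

\begin{lemma}\label{lemimprove}
There is $c_0\in(0,1)$ such that, for every compact set $K$ and every $\eta>0$, there is a compact set $K'\subset\NN_\eta(K)$ with
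$$\capp(K')\geq\capp(K)-\eta\qquad\text{and}\qquad\sing(K')\leq(1-c_0)\sing(K)+\eta.$$
\end{lemma}

\begin{proof}
Since $s<d_*$, there is a domain whose harmonic measure $\omega$ is not carried by any $\HH^s$-null set. So its boundary contains a compact set $S$, of diameter as small as we wish, with $\omega(S)>0$ and $\omega|_S\ll\HH^s$. Lemma \ref{lemcomp} (a), applied to the Green function, gives $\omega|_S\ll e_S$. Therefore
\begin{equation}\label{eqseed}
\sing(S)<\capp(S).
\end{equation}
After a translation and a dilation, $S\subset B(0,1)$. This set is fixed from now on.

We may assume that $\sing(K)>0$. Choose disjoint compact sets $F,Z\subset K$, with $Z\neq\varnothing$, such that
$$\HH^s(Z)=0,\qquad e_K|_F\ll\HH^s,\qquad e_K(K\setminus(F\cup Z))\leq\eta/2.$$
Put $L=F\cup Z$. By \eqref{eqmon}, $e_L\geq e_K|_L$, and so $\capp(K)-\eta/2\leq\capp(L)\leq\capp(K)$.

Let $\tau>0$ be so small that $\NN_{2\tau}(Z)\cap F=\varnothing$, and let $\sigma\ll\tau$. Consider the closed cubes $Q$ of a grid of side length $10\sigma$ which meet $\NN_\tau(Z)$. We may assume that $2Q\subset\NN_{2\tau}(Z)$ for all of them. Denote by $y_Q$ the center of $Q$, and set
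$$S_Q=y_Q+\sigma S,\qquad A=\bigcup_QS_Q,\qquad K'=F\cup A,\qquad\lambda_Q=\sup_Qu_{K'}.$$
The function $u_{K'}$ is harmonic in $\frac32Q\setminus S_Q$, and the supremum $\lambda_Q$ is attained on $\partial Q$. By Harnack's inequality, $u_{K'}\approx\lambda_Q$ on $\partial B(y_Q,2\sigma)$. Lemma \ref{lemcomp} then gives
\begin{equation}\label{eqcopies}
e_{K'}|_{S_Q}\approx\lambda_Q\,e_{S_Q}.
\end{equation}
In view of \eqref{eqseed}, there is $c_0=c_0(n,S)\in(0,1)$ such that
\begin{equation}\label{eqgoodA}
e_{K'}(A\setminus Y)\geq c_0\,e_{K'}(A)\quad\text{ whenever $\HH^s(Y)=0$.}
\end{equation}
Also by \eqref{eqcopies},
$$\int_{\NN_\tau(Z)}u_{K'}\,dy\lesssim\sum_Q\lambda_Q\,\sigma^{n+1}\lesssim\sigma^2\,\frac{\capp(K')}{\capp(S)}.$$
So, by the sub-mean value property, we can choose $\sigma=\sigma(\tau)$ so that $u_{K'}\leq\tau$ on $Z$. With $W=F\cup\NN_{2\tau}(Z)$, the maximum principle yields
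$$u_W\leq u_{K'}\leq u_L+\tau.$$

Now let $\tau\to0$. By Lemma \ref{lemstab}, both $u_W$ and $u_{K'}$ converge to $u_L$ in $L^1_{loc}$, and hence $e_W$ and $e_{K'}$ converge weakly to $e_L$. As $F$ and $Z$ are at positive distance,
$$\capp(K')\to\capp(L),\qquad e_{K'}(A)\to e_L(Z)\geq e_K(Z),\qquad e_W(F)\to e_L(F).$$
Since $e_W|_F\leq e_L|_F$, the last limit means that $e_W|_F\to e_L|_F$ in total variation. Hence, uniformly over the $\HH^s$-null sets $Y$,
$$e_{K'}(F\setminus Y)\geq e_W(F\setminus Y)\geq e_L(F\setminus Y)-o(1)\geq e_K(F)-o(1).$$
Combining this with \eqref{eqgoodA}, we get
$$\sing(K')\leq\capp(K)-e_K(F)-c_0\,e_K(Z)+o(1)\leq(1-c_0)\,e_K(Z)+\frac\eta2+o(1).$$
Since $e_K(Z)\leq\sing(K)$, it suffices to take $\tau$ small.
\end{proof}

\begin{lemma}\label{lemblock}
For every $\ve\in(0,1)$ there is an admissible pair $(K^\ve,F^\ve)$ with
$$B(0,1)\subset K^\ve\subset B(0,4)\qquad\text{and}\qquad e_{K^\ve}(K^\ve\setminus F^\ve)\leq\ve.$$
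\end{lemma}

\begin{proof}
Let $\eta>0$ be small. Starting from $B(0,3)$, apply Lemma \ref{lemimprove} a large number $N$ of times, with parameter $\eta/N$. We obtain a compact set $K\subset B(0,3+\eta)$ with $\capp(K)\geq3^{n-1}-\eta$ and $\sing(K)\leq2\eta$. The mean of $u_K$ over $\partial B(0,3+\eta)$ equals $1-(3+\eta)^{1-n}\capp(K)\lesssim\eta$. So $u_K\lesssim\eta$ in $B(0,2)$.

Let $K^\ve=K\cup B(0,1)$. By \eqref{eqj1} and \eqref{eqmon}, $e_{K^\ve}(B(0,1))\lesssim\eta$, and thus $\sing(K^\ve)\lesssim\eta$. The set where the upper $s$-dimensional density of $e_{K^\ve}$ is infinite is $\HH^s$-null, by \eqref{eqdens}. Hence there are a compact set $F^\ve\subset K^\ve$ with $e_{K^\ve}(K^\ve\setminus F^\ve)\lesssim\eta$ and a constant $C(\eta)$ such that
$$u_{K^\ve}(x)=0\quad\text{ and }\quad e_{K^\ve}(B(x,r))\leq C(\eta)\,r^s\qquad\text{for all $x\in F^\ve$, $r>0$.}$$
By \eqref{eqj2} the pair is admissible. It remains to take $\eta$ to be a small multiple of $\ve$.
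\end{proof}

We denote by $C_\ve\geq1$ an admissibility constant for $(K^\ve,F^\ve)$. We have no control on its size.

\subsection{The coating of a ball}

Let $B$ be a ball of radius $\rho$, and let $0<\sigma\leq\rho/10$ and $\ve\in(0,1)$. Take a maximal $\sigma$-separated set $\{z_i\}\subset\partial B$. It has $\lesssim(\rho/\sigma)^n$ points. The \emph{$(\ve,\sigma)$-coating} of $B$ is the pair
$$\Gamma=B\cup\bigcup_i(z_i+\sigma K^\ve),\qquad G=\bigcup_i(z_i+\sigma F^\ve).$$
Note that $\Gamma\subset1.4B$. Also, $B$ lies in the interior of $\Gamma$, because the open balls with centers $z_i$ and radius $\sigma$ cover $\partial B$.

\begin{lemma}\label{lemcoat}
Let $K\supset\Gamma$ be a compact set with $u_K\leq\lambda$ in $2B$. Then
\begin{equation}\label{eqcoat1}
e_K(\Gamma\setminus G)\lesssim\ve\,\lambda\,\rho^{n-1},
\end{equation}
and, for all $x\in G$,
\begin{equation}\label{eqcoat2}
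\sup_{B(x,r)}u_K\lesssim
\begin{cases}
\lambda\,r/\rho&\text{if $\sigma\leq r\leq\rho/2$,}\\
C_\ve\,(\lambda\,r/\rho)\,(r/\sigma)^a&\text{if $0<r\leq\sigma$.}
\end{cases}
\end{equation}
The implicit constants depend only on $n$.
\end{lemma}

\begin{proof}
Lemma \ref{lemcomp} (a) with $S=B$ gives $u_K\lesssim\lambda\dist(\cdot,B)/\rho$ in $2B$. This proves the first case of \eqref{eqcoat2}, and it shows that $u_K\lesssim\lambda\sigma/\rho$ in $B(z_i,8\sigma)$. The same lemma, now with $S=S_i=z_i+\sigma K^\ve$, gives
$$u_K(y)\lesssim\frac{\lambda\sigma}\rho\,u_{K^\ve}\Big(\frac{y-z_i}\sigma\Big)\ \text{ in $B(z_i,8\sigma)$,}\qquad e_K(S_i\setminus G)\lesssim\frac{\lambda\sigma}\rho\,\sigma^{n-1}\ve.$$
The first estimate implies the second case of \eqref{eqcoat2}. Summing the second one over $i$, and using that $e_K(B)=0$, we get \eqref{eqcoat1}.
\end{proof}

\subsection{The radii $\rho$ and $\sigma$}

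\begin{lemma}\label{lemradii}
Given $M\geq1$, there are pairs $0<\sigma\leq\rho/10$, with $\rho$ and $\psi(\rho)$ arbitrarily small, such that:
\begin{itemize}
\item[(a)] $\vphi(\sigma)\geq M\vphi(\rho)$, and $\vphi\geq\vphi(\rho)$ on $[\sigma,\rho]$.
\item[(b)] $\psi\geq\psi(\rho)$ on $[\rho,1]$.
\item[(c)] In case {\rm(B)}, $\vphi\geq\vphi(\rho)$ on $[\rho,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider case (A). Since $\liminf_{r\to0}\psi(r)=0$, there are arbitrarily small $R$ with $\psi\geq\psi(R)$ on $[R,1]$. Let $\rho$ be a point where $\vphi$ attains its minimum on $(0,R]$. Then $\psi(r)=r\vphi(r)\geq\psi(\rho)$ on $[\rho,R]$, which gives (b). Any small enough $\sigma$ satisfies (a).

In case (B), there are $\sigma_i<R_i\leq1$ with $\vphi(\sigma_i)/\vphi(R_i)\to\infty$. By continuity, $\sigma_i\to0$. Let $\rho_i$ be a point where $\vphi$ attains its minimum on $[\sigma_i,1]$. Then $\vphi(\rho_i)\to0$, and so $\rho_i\to0$. Since $h$ is non-decreasing,
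$$(\rho_i/\sigma_i)^n\geq\vphi(\sigma_i)/\vphi(\rho_i)\longrightarrow\infty.$$
For large $i$ we get $\sigma_i\leq\rho_i/10$, (a) and (c). Clearly (c) implies (b).

In both cases, (b) forces $\psi(\rho)\to0$ as $\rho\to0$.
\end{proof}

\subsection{The balls $B_j$}

In the next lemma we transfer the equilibrium measure of $F$ to the right number of balls of radius $\rho$.

\begin{lemma}\label{lemballs}
Let $(K,F)$ be admissible with $K\subset B(0,5)$, and let $\ve>0$, $M\geq1$. For every small enough $\delta>0$ there are $\sigma$ and $\rho<\delta/100$ as in Lemma \ref{lemradii}, and a finite family of balls $B_j=B(y_j,\rho)$, $j\in J$, with $y_j\in\NN_{\delta/2}(F)$, such that $K_J=K\cup\bigcup_{j\in J}B_j$ satisfies:
\begin{itemize}
\item[(a)] $u_{K_J}\lesssim\psi(r)$ in $B(y_j,r)$, for all $j\in J$ and $\rho\leq r\leq4\delta$.
\item[(b)] $\#J\lesssim1/h(\rho)$.
\item[(c)] $e_{K_J}(F)\leq\ve$.
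\end{itemize}
The implicit constants depend only on $n$ and $h$.
\end{lemma}

\begin{proof}
By \eqref{eqa0}, $\psi(r)\gtrsim r^{1+a_0}$ for $r\leq1$. We take $\delta<1/10$ so small that
\begin{equation}\label{eqdelta}
C_K\,(2r)^{1+a}\leq\psi(r)\quad\text{ for $r\leq4\delta$.}
\end{equation}
In case (A) we also require that $2^{1+a}C_K\,\delta^a\leq\inf_{(0,1]}\vphi$. Let $\sigma,\rho$ be as in Lemma \ref{lemradii}, with $\rho$ very small in terms of all the preceding data. Put
$$\lambda=\psi(\rho),\qquad m=\min_{[\rho,1]}\vphi.$$
For $x\in F$, let $t(x)$ be the largest number $t$ of the form $2^{-k}\delta$, $k\geq1$, such that
\begin{equation}\label{eqstop}
u_K\leq m\,t\quad\text{ in $B(x,2t)$.}
\end{equation}
This condition holds as soon as $2^{1+a}C_K\,t^a\leq m$. So in case (A), $t(x)=\delta/2$ for all $x\in F$. In case (B), $m=\vphi(\rho)\gtrsim\rho^{a_0}$. In both cases,
\begin{equation}\label{eqt0}
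t(x)\geq t_0:=c\,\rho^{a_0/a},
\end{equation}
with $c>0$ independent of $\rho$ and $x$. In particular $t_0\gg\rho$.

Let $D=\bigcup_{x\in F}B(x,t(x))$. Let $\{y_j\}_{j\in J_0}$ be a maximal $\rho/2$-separated subset of $D$, and $B_j=B(y_j,\rho)$. The balls $\frac12B_j$ cover $D$, and the balls $B_j$ have bounded overlap. We choose $J$ to be a subset of the finite set $J_0$ which maximizes
\begin{equation}\label{eqfunctional}
\capp(K_J)-\lambda^2\rho^{n-1}\,\#J.
\end{equation}
Write $v=u_{K_J}$ and $e=e_{K_J}$.

\smallskip
\emph{Proof of {\rm(a)}.} Let $j\in J_0\setminus J$, and let $\nu_j$ be the normalized Lebesgue measure on $B_j$, so that $I(\nu_j)\approx\rho^{1-n}$. Adding $j$ to $J$ does not increase \eqref{eqfunctional}. By \eqref{eqenergy}, this means that $I(e_{K_J\cup B_j}-e)\leq\lambda^2\rho^{n-1}$. Since $u_{K_J\cup B_j}$ vanishes inside $B_j$, the Cauchy--Schwarz inequality gives
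$$\int v\,d\nu_j=\int U(e_{K_J\cup B_j}-e)\,d\nu_j\leq\big(\lambda^2\rho^{n-1}\big)^{1/2}I(\nu_j)^{1/2}\lesssim\lambda.$$
By subharmonicity, $v\lesssim\lambda$ in $\frac12B_j$. For $j\in J$ we have $v=0$ in $\frac12B_j$. Therefore
\begin{equation}\label{eqvD}
v\leq C_2\,\lambda\quad\text{ in $D$,}
\end{equation}
with $C_2=C_2(n)$.

Let $x\in F$ and $t=t(x)$. The function $(v-C_2\lambda)^+$ is subharmonic, vanishes on $B(x,t)$, and is at most $mt$ in $B(x,2t)$ by \eqref{eqstop}. By Lemma \ref{lemcomp} (a),
$$v\lesssim\lambda+m\dist(\cdot,B(x,t))\quad\text{ in $B(x,2t)$.}$$
Now let $y\in B(x,t)$. If $\rho\leq r\leq t$, then $v\lesssim\lambda+mr\leq2\psi(r)$ in $B(y,r)$, by Lemma \ref{lemradii} (b) and the definition of $m$. If $t<r\leq4\delta$, then $B(y,r)\subset B(x,2r)$, and there $v\leq u_K\leq\psi(r)$ by \eqref{eqdelta}. This proves (a).

\smallskip
\emph{Proof of {\rm(b)}.} Let $j\in J$ and $K^-=K_{J\setminus\{j\}}$. Let $\nu$ be the restriction of $e$ to $K_J\setminus K^-\subset B_j$. By \eqref{eqmon}, $e\leq e_{K^-}+\nu$, and so $u_{K^-}\leq v+U\nu$. Removing $j$ from $J$ does not increase \eqref{eqfunctional}. Using \eqref{eqenergy} and the fact that $v=0$ $\nu$-a.e., we deduce that
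$$\lambda^2\rho^{n-1}\leq\capp(K_J)-\capp(K^-)=\int u_{K^-}\,d\nu\leq\int U\nu\,d\nu.$$
For $y\in B_j$, the measure $\nu$ is supported in $B(y,2\rho)$. By \eqref{eqjensen} and (a),
$$U\nu(y)=(n-1)\int_0^\infty\frac{\nu(B(y,t))}{t^n}\,dt\lesssim\int_0^{3\rho}\frac{e(B(y,t))}{t^n}\,dt\lesssim\sup_{4B_j}v\lesssim\lambda.$$
Hence $e(B_j)\geq\|\nu\|\gtrsim\lambda\rho^{n-1}=h(\rho)$. Since the balls have bounded overlap and $\|e\|\leq6^{n-1}$, (b) follows.

\smallskip
\emph{Proof of {\rm(c)}.} By \eqref{eqvD} and \eqref{eqj1},
\begin{equation}\label{eqsmallmass}
e(B(x,r))\lesssim\lambda\,r^{n-1}\quad\text{ for $x\in F$ and $r\leq t(x)/2$.}
\end{equation}
The set $F_0=\{x\in F:t(x)=\delta/2\}$ is covered by $\lesssim\delta^{-n-1}$ balls of radius $\delta/4$ centered in $F_0$. So $e(F_0)\lesssim\lambda\,\delta^{-2}$, which tends to $0$ with $\rho$.

Let $x\in F\setminus F_0$ and $t=t(x)$. Then we are in case (B), so that $\lambda=m\rho$. The condition \eqref{eqstop} fails for $2t$, and $u_K(x)=0$. By \eqref{eqj2},
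$$m\,t\lesssim\int_0^{8t}\frac{e_K(B(x,r))}{r^n}\,dr.$$
By \eqref{eqjensen}, the integral over $(0,\rho)$ is $\lesssim C_K\rho^{1+a}$. For small $\rho$ this is negligible compared with $mt\geq\lambda\gtrsim\rho^{1+a_0}$. Hence there is a radius $r=r(x)\in[\rho,8t]$ of the form $2^k\delta$, $k\in\mathbb Z$, such that
$$e_K(B(x,r))\gtrsim\frac{m\,t\,r^{n-1}}{\log(1/\rho)}.$$
Together with \eqref{eqsmallmass} and \eqref{eqt0}, this gives
$$e(B(x,r/16))\lesssim m\rho\,r^{n-1}\lesssim\frac\rho{t_0}\,\log(1/\rho)\,e_K(B(x,r)).$$
There are $\lesssim\log(1/\rho)$ possible values of $r$. For each of them, cover $\{x\in F\setminus F_0:r(x)=r\}$ by balls $B(x,r/16)$ whose centers belong to this set and are $r/16$-separated. The corresponding balls $B(x,r)$ have bounded overlap. Summing, we get
$$e(F\setminus F_0)\lesssim\frac\rho{t_0}\,\log^2(1/\rho).$$
Since $a_0<a$, this also tends to $0$ with $\rho$. So (c) holds if $\rho$ is small enough.
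\end{proof}

\section{Proof of Theorem \ref{teo2}}

\subsection{First reductions}

It is trivial that (b) implies (a). Suppose that (a) holds. Then \eqref{eqmono} fails, by Theorem \ref{teo1}. If we had $\liminf_{r\to0}\psi(r)>0$, then $\HH^{n-1}(E)<\infty$. All compact subsets of $E$ would have zero capacity \cite[Theorem 8.7]{Mat}, and so $\omega(E)=0$, which is impossible. Thus (a) implies (c), for every gauge.

Let $h$ be regularly varying at $0$ with index $q$. Then $h(r)/r^{q'}$ is almost increasing for $q'<q$ and almost decreasing for $q'>q$. If $q>n$, then \eqref{eqmono} holds, and so (a), (b) and (c) all fail. If $q\leq n$, then \eqref{eqindex} holds, by \eqref{eqwolff}.

It remains to prove that (c) implies (b) under the assumption \eqref{eqindex}. Suppose first that $0<\liminf_{r\to0}\vphi(r)<\infty$. Then the unit sphere has positive and finite $\HH^h$ measure. By rotation invariance, the restriction of $\HH^h$ to the sphere is a multiple of the surface measure, and (b) holds with $\Omega$ equal to the open unit ball. Next, if $\liminf_{r\to0}\vphi(r)=0$, then $\vphi$ is not almost increasing, because otherwise \eqref{eqmono} would hold. So we may assume that we are in one of the cases (A), (B) of Section \ref{secblocks}.

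\subsection{The inductive step}

\begin{lemma}\label{lemstep}
Let $(K,F)$ be admissible with $K\subset B(0,5)$, and let $\ve\in(0,1)$. For every small enough $\delta>0$ there are an admissible pair $(K',F')$ with $K\subset K'\subset\NN_\delta(K)$ and a radius $\rho<\delta/100$ such that:
\begin{itemize}
\item[(a)] $e_{K'}(K'\setminus F')\leq\ve$.
\item[(b)] $e_{K'}(K'\setminus\NN_\delta(F))\leq e_K(K\setminus F)+\ve$.
\item[(c)] $F'\cap\NN_{3\delta}(F)$ can be covered by $\lesssim1/h(\rho)$ balls of radius $2\rho$.
\item[(d)] $u_{K'}\lesssim\psi(r)$ in $B(x,r)$, for all $x\in F'\cap\NN_{3\delta}(F)$ and $0<r\leq\delta$.
\end{itemize}
The implicit constants depend only on $n$ and $h$.
\end{lemma}

\begin{proof}
It suffices to prove the lemma with $C\ve$ in place of $\ve$ in (a) and (b). Choose $\eta>0$ such that $e_K(\NN_\eta(F)\setminus F)\leq\ve$, and set
$$T=(K\cap\NN_\eta(F))\setminus F,\qquad Z=\{x\in K:\dist(x,F)\geq\eta\},$$
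so that $K=F\cup T\cup Z$. Take $\delta<\eta/10$ so small that Lemma \ref{lemballs} applies with $M=C_\ve$. By Lemma \ref{lemstab}, we may also assume that
\begin{equation}\label{eqZ}
e_{K'}(\NN_{\eta/2}(Z))\leq e_K(K\setminus F)+\ve\quad\text{ for all compact $K'$ with $K\subset K'\subset\NN_\delta(K)$.}
\end{equation}

Let $\sigma$, $\rho$ and $B_j$, $j\in J$, be given by Lemma \ref{lemballs}, and let $(\Gamma_j,G_j)$ be the $(\ve,\sigma)$-coating of $B_j$. Cover $Z$ by finitely many balls $B_1',\dots,B_N'$ of radius $\delta/2$ centered in $Z$, and let $(\Gamma_i',G_i')$ be the $(\ve/N,\delta/20)$-coating of $B_i'$. We define
$$K'=K\cup\bigcup_{j\in J}\Gamma_j\cup\bigcup_{i=1}^N\Gamma_i',\qquad F'=\bigcup_{j\in J}G_j\cup\bigcup_{i=1}^NG_i'.$$
We have $\Gamma_j\subset\NN_\delta(F)$ and $\Gamma_i'\subset\NN_\delta(Z)$. Hence $K'\subset\NN_\delta(K)$ and
$$F'\cap\NN_{3\delta}(F)=\bigcup_{j\in J}G_j\subset\bigcup_{j\in J}2B_j.$$
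This gives (c), by Lemma \ref{lemballs} (b). Also $K'\setminus\NN_\delta(F)\subset T\cup\NN_{\eta/2}(Z)$, and $e_{K'}(T)\leq e_K(T)\leq\ve$. So (b) follows from \eqref{eqZ}.

Since $K'\supset K_J$, we have $e_{K'}(F)\leq\ve$, and $u_{K'}\lesssim\psi(\rho)$ in each ball $2B_j$. Thus Lemma \ref{lemcoat} applies to $B_j$ with $\lambda\approx\psi(\rho)$. It applies to $B_i'$ with $\lambda=1$. Therefore
\begin{align*}
e_{K'}(K'\setminus F')&\leq e_{K'}(F)+e_{K'}(T)+\sum_{j\in J}e_{K'}(\Gamma_j\setminus G_j)+\sum_{i=1}^Ne_{K'}(\Gamma_i'\setminus G_i')\\
&\lesssim\ve+\#J\,\ve\,h(\rho)+\ve\,\delta^{n-1}\lesssim\ve,
\end{align*}
which is (a). An admissible pair has $\capp(K)>0$, so by decreasing $\ve$ at the outset we ensure that $F'\neq\varnothing$. The pair $(K',F')$ is admissible by \eqref{eqcoat2} and the bound $u_{K'}\leq1$.

To prove (d), let $x\in G_j$. If $\rho/2\leq r\leq\delta$, then $B(x,r)\subset B(y_j,4r)$, and there $u_{K'}\lesssim\psi(4r)\lesssim\psi(r)$ by Lemma \ref{lemballs} (a). If $\sigma\leq r\leq\rho/2$, then \eqref{eqcoat2} and Lemma \ref{lemradii} (a) give
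$$\sup_{B(x,r)}u_{K'}\lesssim r\,\vphi(\rho)\leq r\,\vphi(r)=\psi(r).$$
Finally, let $r\leq\sigma$. We have $C_\ve\,\vphi(\rho)\leq\vphi(\sigma)$ by the choice of $M$. By \eqref{eqcoat2} and \eqref{eqa0},
$$\sup_{B(x,r)}u_{K'}\lesssim C_\ve\,r\,\vphi(\rho)\,(r/\sigma)^a\leq r\,\vphi(\sigma)\,(r/\sigma)^{a_0}\lesssim\psi(r).$$
This proves (d).
\end{proof}

\subsection{The domain $\Omega$ and the set $E$}

Let $(K_1,F_1)$ be the pair from Lemma \ref{lemblock} with $\ve=1/2$. Given $(K_k,F_k)$, we apply Lemma \ref{lemstep} with $\ve=2^{-k-1}$ and a small $\delta=\delta_k$. We obtain a pair $(K_{k+1},F_{k+1})$ and a radius $\rho_k<\delta_k/100$. Then $e_{K_k}(K_k\setminus F_k)\leq2^{-k}$ for all $k$, and so the closed set
$$A_k=\{x:\dist(x,F_k)\geq2\delta_k\}$$
satisfies $e_{K_{k+1}}(A_k)\leq2^{1-k}$. We take $\delta_1\leq1/2$ and $\delta_{k+1}\leq\rho_k/2$, which keeps all the sets inside $B(0,5)$. By Lemma \ref{lemstab}, we may also take $\delta_{k+1}$ so small that
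\begin{equation}\label{eqAk}
e_L(A_k)\leq2^{2-k}\quad\text{ for all compact $L$ with $K_{k+1}\subset L\subset\NN_{2\delta_{k+1}}(K_{k+1})$.}
\end{equation}

Let $K$ be the closure of $\bigcup_kK_k$, and let $\Omega$ be the unbounded component of $K^c$. The estimate \eqref{eqAk} applies to $L=K$ for every $k$. By the Borel--Cantelli lemma, $e_K$ is carried by the increasing union
$$E_\infty=\bigcup_{l\geq1}E_l,\qquad\text{where }\ E_l=\bigcap_{k\geq l}\NN_{2\delta_k}(F_k).$$

Let $x\in E_l$ and $k\geq l$. There is $x'\in F_{k+1}$ with $|x-x'|\leq2\delta_{k+1}\leq\rho_k$, and then $x'\in\NN_{3\delta_k}(F_k)$. By Lemma \ref{lemstep} (c), it follows that $E_l$ can be covered by $\lesssim1/h(\rho_k)$ balls of radius $3\rho_k$. Letting $k\to\infty$ and then $l\to\infty$, we get
$$\HH^h(E_\infty)\lesssim1.$$
With the same $x$, $k$ and $x'$, let $\delta_{k+1}/4\leq r\leq\delta_k/4$. Then $B(x,2r)\subset B(x',R)$, where $R=2r+2\delta_{k+1}$ satisfies $2r\leq R\leq\min(10r,\delta_k)$. By \eqref{eqj1}, \eqref{eqmon} and Lemma \ref{lemstep} (d),
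$$e_K(B(x,r))\lesssim r^{n-1}\sup_{B(x',R)}u_{K_{k+1}}\lesssim r^{n-1}\psi(R)\lesssim h(r).$$
As $k\geq l$ is arbitrary, $\Theta^{h,*}(\cdot,e_K)\lesssim1$ on $E_\infty$. By \eqref{eqdens} and the Radon--Nikodym theorem,
$$e_K=f\,\HH^h|_{E_\infty}$$
for some bounded Borel function $f\geq0$. Let $E=\{x\in E_\infty\cap\partial\Omega:f(x)>0\}$. The measure $e_K$ is non-zero, is supported on $\partial\Omega$, and has the same null sets as the harmonic measure $\omega$ of $\Omega$. Therefore $0<\HH^h(E)<\infty$, $\omega(\partial\Omega\setminus E)=0$, and $\omega$ is mutually absolutely continuous with $\HH^h|_E$. This completes the proof of Theorem \ref{teo2}. \qed

\subsection{The role of $d_*$}\label{secsharp}

Let $s>n$, and let $L(r)\to\infty$ as $r\to0$. Choose $R_k\in(0,1)$ with $R_{k+1}<R_k/k$ and $L\geq(k!)^s$ on $(0,R_k]$. Let $h$ be the continuous function which equals $r^s$ for $r\geq R_1$, is constant on each interval $[R_k/k,R_k]$, and is a constant multiple of $r^s$ on each of the remaining intervals. Then $h$ is a gauge, $h(r)/r^s$ is non-increasing, and
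$$r^s\leq h(r)\leq L(r)\,r^s\quad\text{ for $r\leq R_1$.}$$
Since $\vphi(R_k/k)=k^n\vphi(R_k)$, the condition \eqref{eqmono} fails. We may assume that $L(r)\leq\log(1/r)$, and then $h$ satisfies (c) in Theorem \ref{teo2}.

If $s<d_*$, Theorem \ref{teo2} shows that $h$ satisfies (b), as claimed in the Introduction. If $s>d_*$, every harmonic measure is carried by a set of dimension at most $d_*$. Such a set is $\HH^h$-null, and so (a) fails. Hence Theorem \ref{teo2} becomes false if $d_*$ is replaced by any larger number in \eqref{eqindex}.

\end{document}
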